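\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{assumption}{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\X}{\mathcal{X}}

\title{Computational complexity of the maximum likelihood estimator for univariate normal mixtures when the ratios of the scale parameters are constrained or penalized}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A constraint or a penalty on the ratios of the scale parameters makes the global maximizer of a normal mixture likelihood consistent. We show that the cost of finding this maximum is quasi-polynomial. For any number of components, and any univariate sample of size $n$ whose range is at most a power of $n$ times its smallest positive gap, the penalized log likelihood can be maximized to within $1/n$ in time $\exp\{O(\log^3 n)\}$. Under the exponential time hypothesis, time $\exp\{c(\log n/\log\log n)^2\}$ is necessary, even for an error of $n^{0.99}$. The algorithm also estimates an arbitrary mixture of $M$ normal densities by a mixture of $M$ normal densities, to Hellinger error $\eps$, from $O(M\eps^{-2}\log(M/\eps))$ observations in time $\exp\{O(\log^3(M/\eps))\}$. Earlier bounds for this task are exponential in $M$.
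\end{abstract}

\section{Introduction}

This paper determines, up to the power of the logarithm in the exponent, how much time is needed to maximize the likelihood of a univariate normal mixture under the constraint of Hathaway (1985) or a ratio penalty of the kind studied by Tanaka (2007). Quasi-polynomial time suffices for every number of components. Under a standard hypothesis of complexity theory, polynomial time does not.

Without a restriction the likelihood has no maximum, since one component can collapse onto an observation (Day, 1969). Hathaway (1985) restored consistency by requiring
\begin{equation}\label{eq:hath}
 \min_{j,j'}\ \sigma_j/\sigma_{j'}\ \ge\ b .
\end{equation}
Ciuperca, Ridolfi and Idier (2003) penalized the scales themselves, and Tanaka and Takemura (2006) bounded them below by a vanishing sequence. Tanaka (2007) proved that $b$ in (\ref{eq:hath}) may be as small as $\exp(-n^d)$, $0<d<1$, and that a penalty on the ratio can replace the constraint. Chen (2017) surveys the consistency theory. Optimal rates for the parameters are also known by now (Hardt and Price, 2015; Zhang, 2026).

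These consistency theorems concern a global maximizer. In practice one runs an EM algorithm (Hathaway, 1986), which gives no such guarantee. The number of critical points is unbounded even for two components (Am\'endola, Drton and Sturmfels, 2016), and bad local maxima persist in the population limit (Jin et al., 2016). A grid search takes time $n^{O(M)}$ for $M$ components. This is exponential in a power of $n$ for sieves such as that of Genovese and Wasserman (2000).

Related problems do not suggest an answer. If the number of components is unrestricted and the scales lie in a fixed interval, the problem is convex (Lindsay, 1983). The $k$-means problem is solvable in polynomial time on the line (Bellman, 1973), but the solution uses the fact that optimal clusters are disjoint intervals, whereas mixture components overlap. The known hardness results need more dimensions: two for $k$-means (Mahajan, Nimbhorkar and Varadarajan, 2012), and an unbounded number for normal mixtures (Tosh and Dasgupta, 2018). To our knowledge, both of the following questions have been open for univariate data.
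\begin{itemize}
\item Can the global maximum be approximated in time that is not exponential in the number of components?
\item Can it be approximated in polynomial time?
\end{itemize}
Theorem~\ref{thm:alg} answers the first question positively. Theorem~\ref{thm:hard} answers the second negatively, under the exponential time hypothesis.

In learning theory the first question appears as \emph{proper learning}: from a sample of an $M$-component mixture, find an $M$-component mixture within distance $\eps$ of it. Enumeration of candidates takes time $(M/\eps)^{O(M)}$ (Daskalakis and Kamath, 2014; Suresh et al., 2014). The algorithm of Li and Schmidt (2017), which also tolerates misspecification, takes time $(M\log\eps^{-1})^{O(M^4)}+\tilde O(M/\eps^2)$. The polynomial time methods we know of return more components (Bhaskara, Suresh and Zadimoghaddam, 2015) or a piecewise polynomial (Compton and Li, 2026). Theorem~\ref{thm:learn} gives a proper estimator in quasi-polynomial time, with a nearly optimal sample size and no assumption on the parameters.

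The algorithm rests on a structural fact. Every univariate normal mixture can be cut recursively, along a tree determined by its upper envelope, so that the two sides of each cut interact through few parameters. Dynamic programming over geometric separators is familiar from Arora (1998) and Marx and Pilipczuk (2015). Our compression of the interactions follows the spirit of Greengard and Rokhlin (1987), and uses Carath\'eodory's theorem as in Ghosal and van der Vaart (2001).

The lower bound exploits the nearly degenerate components that the constraint still permits. Such a component effectively removes a data value from the fit, an effect related to the outlier analysis of Hennig (2004). We show that the choice of values to remove can encode a polynomial reconstruction problem; see Goldreich, Rubinfeld and Sudan (2000) for the hardness of a version over finite fields. Reductions of size about $\exp\sqrt\nu$ from formulas with $\nu$ variables are a known route to quasi-polynomial bounds (Aaronson, Impagliazzo and Moshkovitz, 2014). We also count sign changes along the heat flow, as Kalai, Moitra and Valiant (2010) do.

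Section~\ref{sec:prelim} fixes the notation and the model of computation, Section~\ref{sec:main} states the theorems, and Section~\ref{sec:proofs} proves them. Section~\ref{sec:concl} records what remains open.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Let $\phi(x;\mu,\sigma)$ be the normal density with mean $\mu$ and standard deviation $\sigma$. We put $\phi_v(x)=\phi(x;0,\sqrt v)$ and $\phi=\phi_1$. For $M\ge2$ and a sample $X_1,\dots,X_n$, write
\[
 f(x;\theta)=\sum_{j=1}^M\alpha_j\phi(x;\mu_j,\sigma_j),\qquad
 \ell(\theta)=\sum_{i=1}^n\log f(X_i;\theta),
\]
where the weights $\alpha_j$ are nonnegative with sum one. The smallest and largest scales are $\sigma_{(1)}$ and $\sigma_{(M)}$, and
\[
 \varrho(\theta)=\sigma_{(1)}/\sigma_{(M)},\qquad \Theta_b=\{\theta:\varrho(\theta)\ge b\}\quad(0<b\le1).
\]
Given a positive nondecreasing function $\bar r$, the penalized log likelihood is
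\[
 \ell_{\bar r}(\theta)=\ell(\theta)+\log\bar r(\varrho(\theta)).
\]
Maximization over $\Theta_b$ with $\bar r\equiv1$ is Hathaway's problem.

The \emph{spread} $\Delta$ of a sample is its range divided by the smallest distance between distinct sample values. Ties are allowed. The Hellinger distance is $d_H(f,g)=\|\sqrt f-\sqrt g\|_2$. The letters $c$ and $C$ denote positive constants that may change from line to line.

\subsection{Model of computation}

In upper bounds, an \emph{operation} is an arithmetic operation, a comparison, or an evaluation of $\exp$, $\log$ or $\bar r$ on real numbers. The lower bound concerns deterministic Turing machines. It is conditional on the exponential time hypothesis of Impagliazzo and Paturi (2001), which we now state.

\begin{assumption}\label{ass:eth}
There is $c>0$ such that satisfiability of 3-CNF formulas with $\nu$ variables cannot be decided in time $O(2^{c\nu})$.
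\end{assumption}

\section{Main results}\label{sec:main}

\subsection{Global maximization in quasi-polynomial time}

The first theorem holds for arbitrary data. It asks for more than $M$ distinct values because otherwise $\ell$ is unbounded on $\Theta_b$.

\begin{thm}\label{thm:alg}
Suppose that the sample has more than $M$ distinct values. Let $\eps>0$, and let $N$ be an integer with $N\ge\max\{10,\,n,\,\Delta,\,1/\eps,\,\log(1/b)\}$. A deterministic algorithm finds $\hat\theta\in\Theta_b$ such that
\[
 \ell_{\bar r}(\hat\theta)\ \ge\ \sup_{\theta\in\Theta_b}\ell_{\bar r}(\theta)-\eps
\]
in at most $\exp(C\log^3N)$ operations. The constant $C$ is absolute; in particular it does not depend on $M$. For integer data in $[0,N]$ and $\bar r\equiv1$, the same bound holds for bit operations.
\end{thm}

The bound depends on $b$ only through $\log\log(1/b)$. It therefore covers the exponentially small ratios of Tanaka (2007).

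\begin{cor}\label{cor:iid}
Let the observations be independent, with a common bounded density that has a finite absolute moment of some positive order. Almost surely, for all large $n$ and all $M<n$, each of the following can be maximized to within $1/n$ in $\exp\{O(\log^3n)\}$ operations:
\begin{enumerate}
\item[(a)] $\ell$ over $\Theta_b$, for any $b\ge e^{-n}$;
\item[(b)] $\ell+\kappa\log\varrho$ over all $\theta$, for any $\kappa\ge M+1$.
\end{enumerate}
\end{cor}

\subsection{Impossibility of maximization in polynomial time}

\begin{thm}\label{thm:hard}
Suppose that Assumption~\ref{ass:eth} holds. Fix a rational $d\in(0,1/7]$ and let $b_n=\exp(-n^d)$. There is $c>0$ such that no algorithm solves the following problem in time
\[
 O\bigl(\exp\{c(\log n/\log\log n)^2\}\bigr).
\]
Given $M$ and integers $X_1,\dots,X_n\in[0,n^2]$ with more than $M$ distinct values, compute $\sup_{\theta\in\Theta_{b_n}}\ell(\theta)$ with an error of at most $n^{1-5d}$.
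\end{thm}

Theorem~\ref{thm:alg} solves this problem in time $\exp\{O(\log^3n)\}$. Under Assumption~\ref{ass:eth}, it is thus neither solvable in polynomial time nor NP-hard.

\subsection{Proper estimation without restrictions on the parameters}

In the last theorem the means, scales and weights of the true mixture are arbitrary, and the spread of the sample plays no role.

\begin{thm}\label{thm:learn}
Let $0<\eps\le1/2$. There is an algorithm that uses $CM\eps^{-2}\log(M/\eps)$ independent observations from an arbitrary mixture $f_0$ of at most $M$ normal densities, performs at most $\exp\{C\log^3(M/\eps)\}$ operations, and returns a mixture $\hat f$ of at most $M$ normal densities such that $d_H(\hat f,f_0)\le\eps$ with probability at least $9/10$. The constant $C$ is absolute.
\end{thm}

\section{Proofs}\label{sec:proofs}

Section~\ref{sec:lemmas} collects five lemmas. Section~\ref{sec:dp} contains the algorithm on which Theorems~\ref{thm:alg} and~\ref{thm:learn} rest. The three theorems are then proved in order. The proof of Theorem~\ref{thm:hard} does not use Section~\ref{sec:dp}.

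\subsection{Some lemmas}\label{sec:lemmas}

The first two lemmas serve to discretize the parameter space.

\begin{lem}\label{lem:round}
\textup{(a)} If $0<\delta\le1$, $e^\delta\le\sigma'/\sigma\le e^{3\delta}$ and $|\mu'-\mu|\le\delta\sigma'$, then $\phi(x;\mu',\sigma')\ge e^{-4\delta}\phi(x;\mu,\sigma)$ for all $x$.

\textup{(b)} If $N>M$ and $\sum_{j\le M}\alpha_j\le1$, the weights $\alpha_j'=\lceil(N-M)\alpha_j\rceil/N$ have sum at most one, and $\alpha_j'\ge(1-M/N)\alpha_j$.
\end{lem}

\begin{proof}
The logarithm of the ratio of the two densities has minimum
\[
 -\log(\sigma'/\sigma)-\frac{(\mu'-\mu)^2}{2(\sigma'^2-\sigma^2)} ,
\]
and $\sigma'^2-\sigma^2\ge\delta\sigma'^2/2$. This proves (a). Part (b) is immediate.
\end{proof}

\begin{lem}\label{lem:range}
Let $N\ge\max\{10,n,\log(1/b)\}$. Suppose that the sample has more than $M$ distinct values, at mutual distances between $1$ and $N$. For every $\theta\in\Theta_b$ there is $\theta'$ with
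\[
 \varrho(\theta')\ge\varrho(\theta),\qquad \ell(\theta')\ge\max\{\ell(\theta),-n\log(5N)\},\qquad N^{-2}\le\sigma'_{(M)}\le N .
\]
\end{lem}

\begin{proof}
Project each mean onto the range of the sample, and then replace $\sigma_j$ by $\min\{\sigma_j,N\}$. Neither $\ell$ nor $\varrho$ decreases. If now $\ell<-n\log(5N)$, replace all components by $\phi(\cdot;X_1,N)$.

It remains to bound $t=1/\sigma'_{(M)}$. Some observation is at distance at least $1/2$ from every mean, so $\ell(\theta')\le n(N+\log t)-t^2/8$. For $t\ge N^2$ this is less than $-n\log(5N)$.
\end{proof}

For a bounded interval $W$, let $3W$ be the concentric interval of three times the length.

\begin{lem}\label{lem:poly}
Let $q$ be a polynomial of degree at most two which is nonpositive on $3W$, and either convex or monotone there. For $0<\eta\le1/2$ there is a polynomial of degree at most $C\log(1/\eta)$ that differs from $e^q$ by at most $\eta$ on $W$.
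\end{lem}

\begin{proof}
We claim that $\max_W|q|\le4\min_W|q|$. If $q$ is convex, then $|q|$ is concave and nonnegative on $3W$, and the claim holds with $2$ in place of $4$. Otherwise $|q|$ is convex and monotone. It is then a quadratic with nonnegative coefficients in the distance $y$ from one end of $3W$, and $y$ varies by a factor of $2$ on $W$. This proves the claim.

Hence either $e^q\le\eta$ throughout $W$, and we take the zero polynomial, or $|q|\le4\log(1/\eta)$ throughout $W$, and we truncate the exponential series of $e^q$.
\end{proof}

The remaining two lemmas are needed for Theorem~\ref{thm:hard}. The first shows that a combination of normal densities cannot be very small if its wide components are visible after deconvolution, whatever its narrow components are.

\begin{lem}\label{lem:sign}
Let $u(x)=\sum_{j=1}^kc_j\phi_{v_j}(x-\mu_j)$, with real $c_j$ and $k\ge2$. For $t\in[1/2,1]$ put
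\[
 u_t(x)=\sum_{j:\,v_j>t}c_j\phi_{v_j-t}(x-\mu_j).
\]
If $|u_t|\ge\omega$ on an interval of length $\zeta\le1$, then $\|u\|_1\ge\omega(\zeta/k)^{Ck}$.
\end{lem}

\begin{proof}
Convolution with a normal density does not increase the number of sign changes of a finite signed measure (Karlin, 1968, Chapter~5). Adding a point mass increases it by at most two. We can build $u$ by running the heat flow and inserting the masses $c_j$ at $\mu_j$ in order of decreasing variance. When variance $t$ remains to be added, the current function is $u_t$. Subtracting at that moment a function $\psi$ with $|\psi|\le|u_t|$ creates no sign change. Therefore
\begin{equation}\label{eq:signs}
 u-\psi*\phi_t\ \text{ has at most $2k$ sign changes.}
\end{equation}

Let $D=2k+1$ and $s=\zeta/(4D^2)$. Let $\chi$ be the convolution of $D+1$ uniform densities on intervals of length $s$, translated so that its support lies in the given interval. This support has length at most $1/(2D)$, and $|\chi^{(D)}|\le2^Ds^{-D-1}$. So we may take $\psi=\omega2^{-D}s^{D+1}\chi^{(D)}$.

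The monic Hermite polynomial of degree $D$ for the weight $\phi$ has $D$ real zeros. They have modulus at most $\sqrt{4D+2}$ and are at least $\pi/\sqrt{D+1/2}$ apart (Szeg\H{o}, 1975, Section~6.31). Consequently there are $D+1$ intervals of length $1/D$ on which $\phi_t^{(D)}$ has alternating signs and modulus at least $D^{-CD}$. The same is true of $\chi*\phi_t^{(D)}$ with intervals of length $1/(2D)$.

If each of these intervals contained a point with $|u|<|\psi*\phi_t|$, then (\ref{eq:signs}) would fail. Hence $|u|\ge\omega2^{-D}s^{D+1}D^{-CD}$ throughout one of them.
\end{proof}

\begin{lem}\label{lem:interp}
Let $m\ge2$ and $\xi_i=1+i/(10m)$ for $0\le i<10m$. Let $\mathcal L$ be a linear functional on the span of the functions $x^le^{jx/m}$, $0\le l\le4$, $0\le j<2m$, of modulus at most one on each of these functions. Then $\mathcal L(F)=\sum_i\beta_iF(\xi_i)$ for some coefficients with $|\beta_i|\le m^{Cm}$.
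\end{lem}

\begin{proof}
The required identities prescribe the value and the first four derivatives of the polynomial $\sum_i\beta_iz^i$ at the $2m$ points $z=e^{j/(10m^2)}$. The prescribed numbers are bounded by $m^C$. The points lie in $[1,2]$ and are at least $1/(10m^2)$ apart. Newton's form of the Hermite interpolation polynomial gives the bound.
\end{proof}

\subsection{Maximization over a finite dictionary}\label{sec:dp}

Let $N\ge\max\{10,n,M\}$ be an integer, and let $\mathcal D$ be a set of at most $N$ pairs $(\mu,\sigma)$. A \emph{piece} is a function $\alpha\phi(\cdot;\mu,\sigma)$ with $(\mu,\sigma)\in\mathcal D$ and weight $\alpha\in\{1/N,2/N,\dots,1\}$. A sum of at most $M$ pieces with total weight at most one is called \emph{admissible}.

Let $\X$ be the set of distinct sample values and $n_x$ their multiplicities. We assume $|\X|\ge3$. For a positive function $\tau$ define
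\[
 L(f)=\sum_{x\in\X}n_x\log\{f(x)+\tau(x)\}.
\]

\begin{prop}\label{prop:dp}
Suppose that either \textup{(A)} $\Delta\le N$, or \textup{(B)}
\begin{equation}\label{eq:cauchy}
 \tau(x)=N^{-2}\sum_{(\mu,\sigma)\in\mathcal D}\frac{\sigma}{\pi\{\sigma^2+(x-\mu)^2\}} .
\end{equation}
Then an admissible function that maximizes $L$ to within $1/N$ can be found in $\exp(C\log^3N)$ operations.
\end{prop}

We first describe the algorithm and show that it never overstates the value of its output. We then show that it can reproduce any admissible function almost without loss.

\subsubsection{The dynamic program}

Let $\mathcal Q$ be the set of polynomials of degree at most two obtained as follows. Choose three points $x_1,x_2,x_3\in\X$ and three functions $g_1,g_2,g_3$, each a piece or zero, and interpolate the values $\log\max\{g_l(x_l),\tau(x_l)\}$. There are $N^{O(1)}$ such polynomials.

Let $D=\lceil C\log^2N\rceil$, with a large absolute constant $C$. A \emph{message} is a function on $\X$ of the form
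\[
 \sum_{l=1}^Dc_lg_l-c_0(e^Q+\tau),
\]
where the $g_l$ are pieces, $Q\in\mathcal Q$, and $c_0,\dots,c_D$ are multiples of $N^{-7}$ in $[0,N]$. The number of messages is $N^{O(D)}=\exp\{O(\log^3N)\}$.

A \emph{state} is a tuple $(I,u,v,k,w)$. Here $I$ is a nonempty set of consecutive points of $\X$, $u$ and $v$ are messages, $0\le k\le M$, and $w\in\{0,1/N,\dots,1\}$. It stands for $k$ pieces of total weight $w$ that supply at least $v$ outside $I$, and that expect $u$ on $I$ from the remaining pieces. States are derived, together with a value, by three rules.
\begin{enumerate}
\item[(R0)] If $v\le0$ off $I$ and $u+\tau>0$ on $I$, derive $(I,u,v,0,0)$ with value $\sum_{x\in I}n_x\log\{u(x)+\tau(x)\}$.
\item[(R1)] From $(I,u',v',k,w)$ and a piece $g$ of weight $\alpha$, derive $(I,u,v,k+1,w+\alpha)$ with the same value, provided that $u'\le u+g$ on $I$ and $v\le v'+g$ off $I$.
\item[(R2)] From two states $(I_l,u_l,v_l,k_l,w_l)$, $l=1,2$, where $I_1$ and $I_2$ partition $I$, derive $(I,u,v,k_1+k_2,w_1+w_2)$ with the sum of the two values, provided that
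\[
 u_1\le u+v_2\text{ on }I_1,\qquad u_2\le u+v_1\text{ on }I_2,\qquad v\le v_1+v_2\text{ off }I.
\]
\end{enumerate}
We compute the largest value of every state, in order of increasing $|I|+k$. This takes $\exp\{O(\log^3N)\}$ operations. The output is the sum of the pieces used in a best derivation of a state with $I=\X$ and $u=0$.

Suppose that a derivation of $(I,u,v,k,w)$ uses pieces with sum $f$. By induction on the rules, $v\le f$ off $I$, and the value is at most $\sum_{x\in I}n_x\log\{u(x)+f(x)+\tau(x)\}$. So the output $\hat f$ is admissible, and $L(\hat f)$ is at least the computed value.

It remains to take an arbitrary admissible $f=\sum_jg_j$ and to exhibit a derivation with $I=\X$, $u=0$ and value at least $L(f)-1/N$.

\subsubsection{Partitioning the sample and the components}

Put
\[
 H(x)=\log\max\{\tau(x),\ \max_jg_j(x)\},\qquad x\in\X .
\]
We construct a binary tree of \emph{arcs} $A=[x_-,x_+]$ with endpoints in $\X$. Each arc carries two polynomials $Q_A^{\out}$ and $Q_A^{\inn}$ of degree at most two. Both are at most $H$ on $\X$ and equal to $H$ at $x_\pm$.

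The root is $[\min\X,\max\X]$, with any $Q^{\out}$ that has these properties; a sufficiently convex interpolant will do. If an arc has no point of $\X$ in its interior, it is a leaf, and $Q_A^{\inn}=Q_A^{\out}$. Otherwise let
\begin{equation}\label{eq:lift}
 Q_A^{\inn}(x)=Q_A^{\out}(x)+\lambda(x-x_-)(x_+-x),
\end{equation}
with the largest $\lambda\ge0$ for which $Q_A^{\inn}\le H$ on $\X$. Equality then holds at some interior point of the arc. This point splits $A$ into two children, and both receive $Q_A^{\inn}$ as their outer polynomial. All these polynomials belong to $\mathcal Q$, except for the outer one of the root, which no message will use.

Let $I_A=\X\cap[x_-,x_+)$, with $x_+$ added if $x_+=\max\X$. The sets of the two children partition the set of their parent. With $E_A^{\inn}=\exp(Q_A^{\inn})+\tau$ and $E_A^{\out}=\exp(Q_A^{\out})+\tau$ we have
\begin{equation}\label{eq:mono}
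 E_A^{\out}\le E_A^{\inn}\text{ on }I_A,\qquad E_A^{\inn}\le E_A^{\out}\text{ off }I_A,\qquad E_A^{\inn}\le2(f+\tau)\text{ on }\X .
\end{equation}

Next we distribute the components over the tree. Say that a quadratic $q$ \emph{peaks in} $A$ if $q'(x_-)>0\ge q'(x_+)$. Let $J_A^{\out}$ be the set of $j$ such that $\log g_j-Q_A^{\out}$ peaks in $A$, and define $J_A^{\inn}$ in the same way. There are two exceptions: $J^{\out}$ of the root contains all indices, and $J^{\inn}$ of a leaf is empty.

By (\ref{eq:lift}), $J_A^{\inn}\subset J_A^{\out}$. If $A$ has children $A_1,A_2$, then $J_A^{\inn}$ is the disjoint union of $J_{A_1}^{\out}$ and $J_{A_2}^{\out}$. The next lemma says that the influence crossing each cut is described by one message.

\begin{lem}\label{lem:msg}
Let $J_A^{\inn}\subset J\subset J_A^{\out}$. There are messages $\bar u$ and $\bar v$, both with $c_0=0$, such that
\[
 \Bigl|\bar u-\sum_{j\notin J}g_j\Bigr|\le N^{-5}E_A^{\inn}\ \text{ on }I_A,\qquad
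 \Bigl|\bar v-\sum_{j\in J}g_j\Bigr|\le N^{-5}E_A^{\out}\ \text{ off }I_A .
\]
\end{lem}

\begin{proof}
The second assertion is vacuous for the root. We treat the other cases together. Write $Q$ and $E$ for the relevant polynomial and bound, $Y$ for the relevant subset of $\X$, and $\eta=N^{-7}$. Only the indices in the relevant sum are considered.

We claim that $g_j\le E$ on $Y$, and that there is a linear space of functions on $Y$, of dimension less than $D$, which contains for each $j$ a function $\bar g_j$ with $|g_j-\bar g_j|\le2\eta E$.

Granting this, Carath\'eodory's theorem writes $\sum_j\bar g_j$ as $\sum_jc_j\bar g_j$, where $c_j\ge0$, $\sum c_j\le M$, and at most $D$ coefficients are nonzero. Replace each $\bar g_j$ by $g_j$ on both sides, and round the $c_j$ down to multiples of $\eta$. The total error is at most $5M\eta E\le N^{-5}E$, as required.

For the first assertion at a leaf the claim is trivial, because $Y\subset\{x_-,x_+\}$. Otherwise put $q_j=\log g_j-Q$. If $j\notin J_A^{\inn}$, then $q_j$ is convex or monotone on $A$. If $j\in J_A^{\out}$, then $q_j$ increases up to $x_-$ and decreases from $x_+$ on. So on $A$ in the first case, and on the two outer half-lines in the second,
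\begin{equation}\label{eq:maxpr}
 q_j\le\max\{q_j(x_-),q_j(x_+)\}\le0 .
\end{equation}
In particular $g_j\le E$ on $Y$.

The points of this region whose distance from $\{x_-,x_+\}$ lies in $[2^l,2^{l+1}]$ form two intervals, if we cut $A$ at its midpoint. Call them \emph{cells}. For each cell $W$, the interval $3W$ lies in the region. By Lemma~\ref{lem:poly}, on each cell $g_j$ is within $\eta e^Q$ of $e^Q$ times a polynomial of degree $O(\log N)$.

In case (A), the set $Y$ is covered by $x_\pm$ and $O(\log N)$ cells. This proves the claim.

In case (B), note first that (\ref{eq:cauchy}) implies
\begin{equation}\label{eq:far}
 g_j(x)\le\eta\tau(x)\qquad\text{if }|x-\mu_j|\ge N\sigma_j .
\end{equation}
If $e^{q_j}\le\eta$ at both endpoints, we may take $\bar g_j=0$ by (\ref{eq:maxpr}). Divide the other indices into two groups, according to an endpoint $x_0$ at which $e^{q_j}>\eta$. It suffices to treat one group.

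Let $s=1/\tau(x_0)$. We have $g_j(x_0)>\eta e^{H(x_0)}\ge\eta/s$. Together with (\ref{eq:far}) and (\ref{eq:cauchy}) this gives
\[
 |x_0-\mu_j|<N\sigma_j,\qquad N^{-5}s\le\sigma_j\le N^7s .
\]
Where $|x-x_0|\ge2N^8s$, we take $\bar g_j(x)=0$, by (\ref{eq:far}). For $|x-x_0|\le3N^8s$ we have $|(\log g_j)'(x)|\le N^{19}/s$. So at the remaining points within $N^{-26}s$ of an endpoint, we may take for $\bar g_j(x)$ the value of $g_j$ at that endpoint. All other points are at a distance between $N^{-26}s$ and $2N^8s$ from $\{x_-,x_+\}$, and therefore lie in $O(\log N)$ cells. The claim follows.
\end{proof}

\subsubsection{The end of the proof of Proposition~\ref{prop:dp}}

We follow the tree from the leaves to the root. For each arc $A$, we first derive a state with $I=I_A$ that uses the pieces in $J_A^{\inn}$, by (R0) for a leaf and by (R2) otherwise. We then add the pieces in $J_A^{\out}\setminus J_A^{\inn}$ one at a time by (R1). The whole derivation has $T\le2n+M\le3N$ steps.

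It remains to specify the messages. Consider a state at the arc $A$ which uses the set $J$ of pieces and whose own derivation has $s$ steps. Put
\[
 t=T-s,\qquad \gamma=N^{-5},\qquad U=\sum_{j\notin J}g_j,\qquad V=\sum_{j\in J}g_j .
\]
Subtract $(3t-1)\gamma E_A^{\inn}$ and $(3s-1)\gamma E_A^{\out}$ from the messages of Lemma~\ref{lem:msg}. This gives messages with
\begin{align*}
 U-3t\gamma E_A^{\inn}&\le u\le U-(3t-2)\gamma E_A^{\inn}&&\text{on }I_A,\\
 V-3s\gamma E_A^{\out}&\le v\le V-(3s-2)\gamma E_A^{\out}&&\text{off }I_A .
\end{align*}
At the root we take $v=0$ instead, and in the last state $u=0$. The displayed bounds still hold.

In (R2) we have $s=s_1+s_2+1$, $t_1=t+s_2+1$, $U_1=U+V_2$ and $V=V_1+V_2$. Moreover $E^{\out}_{A_1}=E^{\out}_{A_2}=E_A^{\inn}$. By (\ref{eq:mono}),
\begin{align*}
 u_1&\le U+V_2-(3t+3s_2+1)\gamma E_A^{\inn}\le u+v_2-\gamma\tau&&\text{on }I_{A_1},\\
 v&\le V_1+V_2-(3s_1+3s_2+1)\gamma E_A^{\inn}\le v_1+v_2-\gamma\tau&&\text{off }I_A ,
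\end{align*}
and symmetrically for $u_2$. The inequalities of (R1) hold in the same way, since $s=s'+1$ and $t'=t+1$. In (R0) we have $V=0$ and $U=f$. Thus $v\le-\gamma\tau$ off $I_A$, and $u+\tau\ge(1-6T\gamma)(f+\tau)$ on $I_A$.

The derivation is therefore valid, and its value is at least
\[
 L(f)+n\log(1-18N^{-4})\ge L(f)-1/N .
\]
This proves Proposition~\ref{prop:dp}. We note for later use that every inequality required by the rules holds with a margin of $N^{-5}\tau$. \qed

\subsection{Proof of Theorem~\ref{thm:alg}}

\paragraph{The dictionaries}
Rescale the sample so that its distinct values are at mutual distances between $1$ and $N$. Put $\delta=N^{-3}$ and $\tau\equiv e^{-N^3}$. Let $G$ be the set of numbers $e^{l\delta}$, $l\in\Z$, in $[e^{-2N},2N]$.

For each pair $s\le s'$ in $G$ with $s/s'\ge b$, form the dictionary of all $(\mu,\sigma)$ with $\sigma\in G\cap[s,s']$ and $\mu=X_i+l\delta\sigma$ for some $i$ and some integer $|l|\le N^5$. Apply Proposition~\ref{prop:dp}(A) with a large fixed power $N'$ of $N$ in place of $N$. Normalize each nonzero output, and fill it up to $M$ components with copies of weight zero. Return the candidate with the largest $\ell_{\bar r}$. The number of operations is $\exp\{O(\log^3N)\}$.

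\paragraph{Comparison with an arbitrary parameter}
Let $\theta\in\Theta_b$. Because $\bar r$ is nondecreasing, we may assume that $\theta$ has the properties of $\theta'$ in Lemma~\ref{lem:range}. Its scales then lie in $[e^{-2N},N]$.

Multiply all scales by a common factor in $[e^{2\delta},e^{3\delta}]$ that brings the smallest one into $G$, and then round each down to $G$. Every scale has been multiplied by a factor in $[e^\delta,e^{3\delta}]$. The new extreme scales $s,s'$ satisfy $s/s'\ge\varrho(\theta)$.

A component whose mean is more than $N^2\sigma_j$ from every observation has density at most $e^{2N-N^4/2}\le\tau$ on the sample. Drop such components, and round the others by Lemma~\ref{lem:round}. We obtain a function $f'$, admissible for the pair $(s,s')$, with $f'+\tau\ge e^{-5\delta}f(\cdot;\theta)$ on the sample. The output $\hat f$ for this pair therefore satisfies
\[
 L(\hat f)\ge\ell(\theta)-5n\delta-1/N'\ge-n\log(5N)-1 .
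\]
Each term $\log\{\hat f(X_i)+\tau\}$ is at most $2N$, and hence each is at least $-3N^2$. Removing $\tau$ thus costs at most $2ne^{3N^2-N^3}$. Normalization does not decrease the likelihood. So this candidate has log likelihood at least $\ell(\theta)-1/N$ and ratio at least $\varrho(\theta)$.

\paragraph{Bit operations}
For integer data in $[0,N]$, all values of the polynomials in $\mathcal Q$ on $\X$ are bounded by $N^{O(1)}$. All messages can therefore be evaluated to a small fraction of the margin $N'^{-5}\tau$ with $N^{O(1)}$ bits. Accepting only the inequalities certified at this accuracy keeps the algorithm sound and keeps the derivation constructed above. \qed

\begin{proof}[Proof of Corollary~\ref{cor:iid}]
Suppose that the moment of order $p>0$ is finite. The probability that two of $n$ observations are within $n^{-4}$ of each other, or that one exceeds $n^{3/p}$ in modulus, is $O(n^{-2})$. By the Borel--Cantelli lemma, eventually there are no ties and $\Delta\le n^{O(1)}$. This gives (a).

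For (b), rescale so that the smallest gap is one, and let $t=1/\sigma_{(M)}$. At most $M$ observations are at distance less than $1/2$ from some mean, and there $f\le t/\varrho$. At the others $f\le1$, and $f\le te^{-t^2/8}$ if $t\ge2$. Maximizing over $t$ gives
\[
 \ell\le M\log(1/\varrho)+n\log(4n).
\]
A single normal density achieves $-n\log(5\Delta)$ with $\varrho=1$. We may therefore restrict to $\Theta_b$ with $b=(20n\Delta)^{-n}$ and apply Theorem~\ref{thm:alg}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:hard}}

Fix a 3-CNF formula with $\nu$ variables and no repeated clause. Let $m=\lceil C\sqrt\nu\,\rceil$, with $C$ large enough for Lemma~\ref{lem:arith} below. We may assume that $m$ is large.

The plan is as follows. We encode the formula in the values of a polynomial of degree less than $m$. The coefficients of this polynomial become small perturbations of the weights of $m$ strongly overlapping components, which fit the bulk of the sample. Each of the other components collapses onto one of many repeated data values. Choosing these values optimally amounts to maximizing a function that detects satisfiability.

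\subsubsection{Encoding the formula in a polynomial}

\begin{lem}\label{lem:arith}
In time $m^{O(m)}$ one can construct sets $S_u\subset\Z$, $0\le u<8m^3$, which are periodic with a common period at most $4^m$ and have the following properties.
\begin{enumerate}
\item[(a)] If the formula is satisfiable, some polynomial $P$ of degree less than $m$, with coefficients bounded by $m^{O(m)}$, has $P(u)\in S_u$ for all $u$.
\item[(b)] If not, every real polynomial $P$ of degree less than $m$ has $\dist(P(u),S_u)\ge m^{-4m}$ for some $u$.
\end{enumerate}
\end{lem}

\begin{proof}
By the prime number theorem, $(m,2m]$ contains distinct primes $p_{li}$, $1\le l\le3$, $1\le i\le s$, with $s\ge m/(4\log m)$. Their product divides $\binom{2m}m$, so it is at most $4^m$. Divide the variables into blocks of at most $\log_2m$ variables, indexed by pairs $(t,i)$ with $0\le t<m$ and $1\le i\le s$. Code the assignments of each block by integers in $[0,m)$.

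We impose two kinds of conditions on integers $z_u$.
\begin{itemize}
\item For each block $(t,i)$, the residues of $z_t$ modulo $p_{1i},p_{2i},p_{3i}$ are the same number, and this number is a code for the block.
\item Suppose that the three literals of a clause belong to the blocks $(t_l,i_l)$. Let $0\le u<8m^3$ solve $u\equiv t_l\pmod{p_{li_l}}$ for $l=1,2,3$. For at least one $l$, the residue of $z_u$ modulo $p_{li_l}$ is a code that makes the $l$th literal true.
\end{itemize}
Let $S_u$ be the set of integers that meet all conditions on $z_u$.

Suppose that $P$ has degree less than $m$ and that $P(0),\dots,P(m-1)$ are integers. Then $P$ is integer valued on $\Z$. For a prime $p>m$, its $p$th difference vanishes, and reduction of this identity modulo $p$ gives
\begin{equation}\label{eq:period}
 P(u+p)\equiv P(u)\pmod p .
\end{equation}
Given a satisfying assignment, choose $P(0),\dots,P(m-1)\in[0,4^m]$ to carry its codes, by the Chinese remainder theorem. Then (\ref{eq:period}) proves (a).

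Conversely, suppose that all distances in (b) are less than $m^{-4m}$. Let $\bar P$ interpolate the integers nearest to $P(0),\dots,P(m-1)$. By Lagrange's formula,
\[
 |P(u)-\bar P(u)|\le m(8m^3)^{m-1}m^{-4m}<1/4\qquad(0\le u<8m^3).
\]
Hence $\bar P(u)\in S_u$ for all $u$. By (\ref{eq:period}), the codes carried by $\bar P(0),\dots,\bar P(m-1)$ satisfy every clause.
\end{proof}

If some $S_u$ is empty, the formula is unsatisfiable. We assume from now on that none is.

\subsubsection{The overlapping components}

For $a=(a_{jl})\in\R^{3m}$, where $0\le j<m$ and $0\le l\le2$, write $|a|=\max|a_{jl}|$ and $s_j(x)=a_{j0}+a_{j1}x+a_{j2}x^2$. Define
\[
 g_a(x)=\frac1m\sum_{j}\phi(x-j/m)e^{s_j(x)},\qquad f_*=g_0,\qquad
 Z_a(x)=\sum_j\frac{\phi(x-j/m)}{mf_*(x)}\,s_j(x).
\]
For $|a|<1/2$, the function $g_a$ is a positive combination of $m$ normal densities, with variances $(1-2a_{j2})^{-1}$. The coefficients of the $s_j$ in $Z_a$ are probabilities, and their logarithmic derivatives are bounded by one. Therefore
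\begin{equation}\label{eq:Z}
\begin{aligned}
 |Z_a|+|Z_a'|+|\log(g_a/f_*)|&\le C|a|(1+x^2),\\
 |\log(g_a/f_*)-Z_a|&\le C|a|^2(1+x^2)^2 .
\end{aligned}
\end{equation}

\begin{lem}\label{lem:ident}
There is $K_0=m^{O(m)}$ with the following property. If $g$ is a nonnegative combination of at most $m$ normal densities and $\|g-f_*\|_1\le1/K_0$, then $g$ has exactly $m$ components, and $g=g_a$ with $|a|\le K_0\|g-f_*\|_1$. Moreover,
\begin{equation}\label{eq:fisher}
 \int Z_a^2f_*\ge|a|^2/K_0^2\qquad\text{for all }a .
\end{equation}
\end{lem}

\begin{proof}
Let $u=f_*-g$ and $\zeta=m^{-5}$. The mass of $g$ is at most $2$. Suppose that, for some $j$, no component of $g$ has mean within $\zeta$ of $j/m$ and variance within $\zeta^2$ of $1$.

Take $t=1-\zeta^4$ in Lemma~\ref{lem:sign}, and consider $|x-j/m|\le\zeta^2$. There the $j$th component of $f_*$ contributes at least $\phi(1)/(m\zeta^2)$ to $u_t$. A component of $g$ that appears in $u_t$ either has remaining variance at least $\zeta^2$, or has its mean at distance at least $\zeta/2$ from $x$. In both cases its density at $x$ is at most $1/\zeta$. So $u_t\ge1$ on this interval, and $\|u\|_1\ge m^{-Cm}$. This is impossible if $K_0$ is large enough.

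Thus $g$ has exactly $m$ components. We label their weights, means and variances $w_j,\mu_j,v_j$ so that $|\mu_j-j/m|\le\zeta$ and $|v_j-1|\le\zeta^2$. Put $s=m^{-2}$ and
\[
 (e_{j0},e_{j1},e_{j2})=\Bigl(mw_j-1,\ \frac{\mu_j-j/m}{s},\ \frac{v_j-1}{s^2}\Bigr),\qquad e_j=\max_l|e_{jl}| .
\]
Now take $t=1-s^2$. In the variable $y=(x-j/m)/s$, the $j$th pair of components contributes to $-ms\,u_t$ the function
\[
 (1+e_{j0})\,\phi_{1+e_{j2}}(y-e_{j1})-\phi(y).
\]
Since $|e_{j1}|,|e_{j2}|\le m^{-3}$, on $[-1,1]$ this equals
\[
 \phi(y)\{e_{j0}+e_{j1}y+e_{j2}(y^2-1)/2\}+O(m^{-3}e_j).
\]
Its modulus is therefore at least $ce_j$ on a subinterval of length $c$. For $|y|\ge m/2$ its modulus is at most $e_j\exp(-m)$, by the mean value theorem.

Adjacent centres are $m$ apart in the variable $y$. Choosing $j$ with $e_j$ largest, we see that the other pairs are negligible on that subinterval. Lemma~\ref{lem:sign} gives $\|u\|_1\ge m^{-Cm}\max_je_j$. Hence the $e_j$ are small, and $g=g_a$ with $|a|\le C\max_je_j$.

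Finally, apply this to $g_{\epsilon a}$ and let $\epsilon\to0$. We get $|a|\le K_0\int|Z_a|f_*$, which implies (\ref{eq:fisher}).
\end{proof}

\subsubsection{A function that detects satisfiability}

The function in the next lemma will be the second order approximation to the log likelihood. Each maximum in it represents the choice whether to place a collapsed component on a data value.

\begin{lem}\label{lem:hinge}
In time $m^{O(m)}$ one can construct $K=m^{O(m)}$, a number $\Gamma_0$, and a function
\[
 \Gamma(a)=-\frac12\int Z_a^2f_*+p\sum_{i=1}^A\max\{Z_a(t_i),c_i\}+\lambda(a),
\]
where $\lambda$ is linear and $0<p\le1$, with the following properties. The numbers $A$, $1/p$, $t_i$, $c_i$, $\Gamma_0$ and the coefficients of $\lambda$ are at most $K$ in modulus.
\begin{enumerate}
\item[(a)] If the formula is satisfiable, then $\Gamma(a^*)\ge\Gamma_0+1/K$ for some $a^*$ with $|a^*|\le K$ and $a^*_{j1}=a^*_{j2}=0$ for all $j$.
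\item[(b)] If not, then $\Gamma(a)\le\Gamma_0-1/K$ for all $a\in\R^{3m}$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Step 1: an energy.}
Let $W=f_*/\phi$, which lies between two positive constants on $[0,2]$. With $y=e^{x/m}$ we have
\[
 W(x)Z_a(x)=P_0(y)+xP_1(y)+x^2P_2(y),\qquad P_l(y)=\frac1m\sum_ja_{jl}e^{-j^2/(2m^2)}y^j .
\]
For $0\le u<8m^3$ put $y_u=1+u/m^5$ and $x_u=m\log y_u\in[0,8/m]$. Then $u\mapsto P_0(y_u)$ is a polynomial of degree less than $m$, and every such polynomial arises in this way.

The terms $P_1$ and $P_2$ come from moving the means and variances, and we must suppress them. For $0<\gamma\le1/2$ and polynomials $F_l$ of degree less than $2m$, define
\[
 \mathcal L\Bigl(\sum_{l=0}^4x^lF_l(y)\Bigr)=\sum_u\{\gamma F_2(y_u)+F_4(y_u)\}.
\]
Then
\[
 \mathcal L(W^2Z_a^2)=\sum_u\{\gamma(P_1^2+2P_0P_2)+P_2^2\}(y_u)
 \ge\sum_u\{\gamma P_1^2+\gamma P_2^2-2\gamma^2P_0^2\}(y_u).
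\]
Define
\[
 \mathcal E(a)=\mathcal L(W^2Z_a^2)+\gamma\sum_u\dist\bigl(W(x_u)Z_a(x_u),S_u\bigr)^2 .
\]
If the formula is satisfiable, Lemma~\ref{lem:arith}(a) gives $a^*$ with $P_1=P_2=0$, $|a^*|\le m^{O(m)}$ and $\mathcal E(a^*)=0$. In general,
\[
 \dist(P_0(y_u),S_u)\le\dist(W(x_u)Z_a(x_u),S_u)+|P_1(y_u)|+|P_2(y_u)| .
\]
So if the formula is unsatisfiable, Lemma~\ref{lem:arith}(b) gives
\begin{equation}\label{eq:energy}
 \mathcal E(a)\ge\gamma m^{-8m}/3-Cm^3\gamma^2|a|^2 .
\end{equation}

By Lemma~\ref{lem:interp}, we can write $\mathcal E(a)=\sum_{t\in T_0}\Psi_t(Z_a(t))$, where $T_0\subset[0,2]$ consists of the points $x_u$ and $\xi_i$. Each $\Psi_t(z)$ is a multiple of $z^2$ or equals $\gamma\,\dist(W(t)z,S_u)^2$. Note that $z^2-\dist(z,S)^2=\max_{s\in S}(2sz-s^2)$ is convex. Hence there is $R=m^{O(m)}$, independent of $\gamma$, such that $Rz^2-\Psi_t(z)$ is convex, the one-sided derivatives of $\Psi_t$ on $[-R,R]$ are bounded by $2R^2$, and $|a^*|\le R$.

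\emph{Step 2: cancelling the quadratic term.}
Let $0<\zeta<m^{-5}$. Partition $[-1/\zeta,1/\zeta]$ into at most $3\zeta^{-3}$ intervals. Each point of $T_0$ is the midpoint of an interval of length $\zeta$, and all other intervals have length at most $\zeta^2$. Let $T$ be the set of midpoints, and let $\omega_t$ be the integral of $f_*$ over the interval of $t$. By (\ref{eq:Z}),
\begin{equation}\label{eq:quad}
 \Bigl|\sum_{t\in T}\omega_tZ_a(t)^2-\int Z_a^2f_*\Bigr|\le Cm^3\zeta^2|a|^2 .
\end{equation}
Also $\omega_t\ge\zeta/25$ for $t\in T_0$. Put $\kappa=\zeta/(50R)$, and put $\Psi_t=0$ for $t\notin T_0$. The functions
\[
 \Phi_t(z)=\omega_tz^2/2-\kappa\Psi_t(z)
\]
are then convex, with derivatives bounded by $2R\omega_t$ on $[-R,R]$.

Let $p=\zeta^7$. Define $\tilde\Phi_t$ by $\tilde\Phi_t(0)=\Phi_t(0)$ and $\tilde\Phi_t'(z)=p\lfloor\Phi_t'(\bar z)/p\rfloor$, where $\bar z$ is the point of $[-R,R]$ nearest to $z$ and right derivatives are used. By convexity, $\tilde\Phi_t(z)\le\Phi_t(z)+p|z|$ for all $z$. On $[-R,R]$ we also have $\tilde\Phi_t(z)\ge\Phi_t(z)-p|z|$.

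Each $\tilde\Phi_t$ is an affine function plus finitely many terms $p\max\{z,c\}$ with $|c|\le R$. Therefore
\[
 \tilde\Gamma(a)=-\frac12\int Z_a^2f_*+\sum_{t\in T}\tilde\Phi_t(Z_a(t))
\]
has the form required of $\Gamma$, up to an additive constant.

\emph{Step 3: choice of $\gamma$ and $\zeta$.}
The slopes of $\tilde\Phi_t$ are bounded by $2R\omega_t+p$, and $\tilde\Gamma(0)\le0$. By (\ref{eq:Z}) and (\ref{eq:fisher}),
\[
 \tilde\Gamma(a)\le-|a|^2/(2K_0^2)+CR|a| .
\]
So there is $R'=m^{O(m)}$, $R'\ge R$, independent of $\gamma$ and $\zeta$, such that $\tilde\Gamma(a)\le-1$ for $|a|>R'$. For $|a|\le R'$, (\ref{eq:quad}) gives
\[
 \tilde\Gamma(a)\le-\kappa\mathcal E(a)+Cm^3\zeta^2R'^2 .
\]
In the satisfiable case $|Z_{a^*}|\le R$ everywhere, so $\tilde\Gamma(a^*)\ge-Cm^3\zeta^2R'^2$.

Choose $\gamma=m^{-O(m)}$ so that the right side of (\ref{eq:energy}) is at least $\gamma m^{-8m}/4$ for $|a|\le R'$. Since $\kappa$ is proportional to $\zeta$, we can then choose $\zeta=m^{-O(m)}$ so that $Cm^3\zeta^2R'^2\le\epsilon$, where $\epsilon=\kappa\gamma m^{-8m}/16$. Now $\tilde\Gamma(a^*)\ge-\epsilon$ in the satisfiable case, and $\tilde\Gamma\le-3\epsilon$ everywhere in the other case. The lemma follows.
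\end{proof}

\subsubsection{The sample and its likelihood}

\paragraph{Setting up constants}
We may assume that $K\ge K_0$ is an integer with $\log K$ of order $m\log m$. Let $n=K^{C_1}$, where the integer $C_1=C_1(d)$ is large. Put
\[
 B=n^d,\qquad b_n=e^{-B},\qquad \delta=B^{-2}.
\]
Since $d\le1/7$, we have $B/n\le\delta^3$. The symbol $O^*(\cdot)$ hides a fixed power of $K$ that does not depend on $C_1$. In particular $\log n=O^*(1)$. We take $C_1$ so large that every such power occurring below is less than $B^{1/10}$.

Move the points $t_i$ of Lemma~\ref{lem:hinge} to distinct points of $n^{-1}\Z$, each by at most $A/n$. This changes $Z_a(t_i)$ by $O^*(|a|/n)$. We keep the names $t_i$ for the new points, while $\Gamma$ remains as in the lemma.

\paragraph{The sample}
We construct one instance for each $k\in\{0,\dots,A\}$, with $M=m+k$. By Lemma~\ref{lem:interp} there are $\beta_i=O^*(1)$ with
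\[
 \sum_i\beta_iZ_a(\xi_i)=\lambda(a)+kp\,a_{02}\qquad\text{for all }a .
\]
The last term will offset the dependence of the constraint on the largest scale. Let
\[
 \rho=f_*+\delta B\sum_i\beta_i\mathbf 1_{[\xi_i,\,\xi_i+1/B]} .
\]
Then $f_*/2\le\rho\le2f_*$. Choose $p_i\in[\delta p/2,2\delta p]$ to solve
\begin{equation}\label{eq:pi}
 p_i\bigl\{B+\log p_i-1-\log(\sqrt{2\pi}f_*(t_i))\bigr\}=\delta pB+\delta^2pc_i .
\end{equation}
The expression in braces is $B+O^*(1)$. So a solution exists, and $p_i=\delta p\{1+O^*(1/B)\}$.

Let $S=\int\rho+\sum_ip_i=1+O^*(\delta)$. The sample has size $n$. It contains $\lfloor np_i/S\rfloor$ copies of each $t_i$. The remaining $n'$ observations, called \emph{bulk points}, are the quantiles of the normalized $\rho$ at the levels $(i-\frac12)/n'$, rounded to $n^{-1}\Z$. All observations lie in $[-\sqrt B,\sqrt B]$, and each value is taken by $O(1)$ bulk points. In particular there are more than $M$ distinct values.

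It is convenient to drop the normalization of the weights. For a nonnegative combination $f$ of $M$ normal densities with scale ratio at least $b_n$, put
\[
 \Lambda(f)=\frac Sn\sum_{i=1}^n\log f(X_i)-\int f .
\]
The best multiple of a given $f$ has mass $S$, so
\begin{equation}\label{eq:poisson}
 \sup_f\Lambda(f)=\frac Sn\sup_{\theta\in\Theta_{b_n}}\ell(\theta)+S\log S-S .
\end{equation}
We shall compare this supremum with the number
\[
 \Lambda_k=\int\rho\log f_*-1+\sum_ip_i\log f_*(t_i)+k\delta pB .
\]

\paragraph{Two approximations}
Let $F$ be a sum of $O^*(1)$ weighted normal densities $F_j$, with $\delta^3f_*\le F\le e^B$. On $[-\sqrt B,\sqrt B]$ we have $F\ge e^{-B}$, and hence
\[
 |(\log F)'|\le\sum_j|F_j'|/\max\{F_j,e^{-B}\}.
\]
Each $F_j$ is unimodal, so $\log F$ has total variation $O^*(B)$ on this interval. The distribution function of the bulk points, each given mass $S/n$, differs from that of $\rho$ by $O^*(1/n)$. Outside the interval, the integral of $\rho|\log F|$ is at most $e^{-B/4}$. Integration by parts gives
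\begin{equation}\label{eq:bulk}
 \frac Sn\sum_{\text{bulk}}\log F(X_i)=\int\rho\log F+O^*(\delta^3).
\end{equation}
Likewise, against a function bounded by $O(B)$, the copies of $t_i$ may be given total mass $p_i$ at a cost of $O^*(\delta^3)$.

Next define
\[
 \mathcal B(F)=\int\rho\log(F/f_*)-\int(F-f_*).
\]
With $z=\log(F/f_*)$, this equals $-\int f_*(e^z-1-z)+\int(\rho-f_*)z$. By (\ref{eq:Z}) and the choice of the $\beta_i$, for $|a|\le c$,
\begin{equation}\label{eq:expand}
\begin{aligned}
 \mathcal B(g_a)&=-\frac12\int Z_a^2f_*+\delta\lambda(a)+\delta kp\,a_{02}+O^*(r(a)),\\
 p_i\log\frac{g_a(t_i)}{f_*(t_i)}&=\delta pZ_a(t_i)+O^*(r(a)),
\end{aligned}
\end{equation}
where $r(a)=|a|^3+\delta|a|^2+\delta|a|/B$.

\paragraph{Satisfiable formulas}
Take $a^*$ from Lemma~\ref{lem:hinge}(a). Let $I=\{i:c_i>Z_{a^*}(t_i)\}$ and $k=|I|$, and consider
\[
 f=g_{\delta a^*}+\sum_{i\in I}p_i\phi(\cdot;t_i,b_n).
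\]
It has $m+k$ components, with scales $1$ or $b_n$. At the copies of $t_i$, $i\in I$, use $f\ge p_ie^B/\sqrt{2\pi}$. At all other observations use $f\ge g_{\delta a^*}$. By (\ref{eq:pi}), (\ref{eq:bulk}) and (\ref{eq:expand}),
\begin{equation}\label{eq:yes}
 \Lambda(f)\ge\Lambda_k+\delta^2\Gamma(a^*)-O^*(\delta^2/B)\ge\Lambda_k+\delta^2\Bigl(\Gamma_0+\frac1{2K}\Bigr).
\end{equation}

\paragraph{Unsatisfiable formulas}
We show that for every $k$ and every feasible $f$,
\begin{equation}\label{eq:no}
 \Lambda(f)\le\Lambda_k+\delta^2\Bigl(\Gamma_0-\frac1{2K}\Bigr).
\end{equation}
We may assume that $f$ has mass $S$ and that
\begin{equation}\label{eq:near}
 \Lambda(f)\ge\Lambda_k-2K\delta^2 .
\end{equation}
By Lemma~\ref{lem:range}, applied to the sample multiplied by $n$ with $N=n^2$, we may also assume that the largest scale $\bar\sigma$ of $f$ satisfies $|\log\bar\sigma|\le5\log n$. Then $f\le e^{2B}$.

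Call a component \emph{thin} if its scale is at most $e^{-\sqrt B}$. Let $g$ be the sum of the other components, and let $F=g+\delta^3f_*$. Then $F\le e^{\sqrt B}$. Attach each thin component to a point of $n^{-1}\Z$ nearest to its mean. At every other point of this lattice its density is at most $\exp(-e^{\sqrt B})$. So $f\le F$ at every observation to which no thin component is attached. The bulk points to which one is attached number $O(M)$, and replacing $f$ by $F$ there costs $O^*(B/n)$.

Let $I$ be the set of $i$ for which some thin component is attached to $t_i$, and let $w_i$ be the total weight of these components. The constraint gives $f(t_i)\le F(t_i)+w_ih$, where $h=e^B/(\sqrt{2\pi}\,\bar\sigma)$. Maximizing over $w_i$, we get
\[
 p_i\log\{F(t_i)+w_ih\}-w_i\le p_i\{\log(p_ih)-1\}+F(t_i)/h ,
\]
and $F(t_i)/h\le\delta^3$. With (\ref{eq:pi}) and (\ref{eq:bulk}) we obtain
\begin{equation}\label{eq:master}
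\begin{aligned}
 \Lambda(f)-\Lambda_k\le{}&\mathcal B(F)+\sum_{i\notin I}p_i\log\frac{F(t_i)}{f_*(t_i)}+\sum_{i\in I}(\delta^2pc_i-p_i\log\bar\sigma)\\
 &+(|I|-k)\delta pB+O^*(\delta^3).
\end{aligned}
\end{equation}

We first use (\ref{eq:master}) to find the structure of $f$. The two sums are at most $O^*(\delta\sqrt B)$, and
\[
 \mathcal B(F)=\mathcal B(\rho)-\int\{\rho\log(\rho/F)-\rho+F\}\le O^*(\delta^2B)-d_H(F,\rho)^2 .
\]
Comparison with (\ref{eq:near}) shows that $|I|\ge k$ and $d_H(F,\rho)^2=O^*(1/B)$. Thus $g$ has at most $m$ components, and $\|g-f_*\|_1=O^*(B^{-1/2})$. By Lemma~\ref{lem:ident}, $g$ has exactly $m$ components, and $g=g_a$ with $|a|=O^*(B^{-1/2})$. It follows that $|I|=k$. Also,
\[
 \log\bar\sigma\ge-\tfrac12\log(1-2a_{02})\ge a_{02}.
\]

Now $0\le\log(F/g_a)\le\delta^3f_*/g_a$. By (\ref{eq:Z}), we can therefore replace $F$ by $g_a$ in (\ref{eq:master}) at a cost of $O^*(\delta^3)$. Insert (\ref{eq:expand}). The term $\delta kp\,a_{02}$ cancels against $-\sum_{i\in I}p_ia_{02}$, up to $O^*(r(a))$. We get
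\[
 \Lambda(f)-\Lambda_k\le\delta^2\Gamma(a/\delta)+O^*(r(a)+\delta^3).
\]
By (\ref{eq:fisher}) and $|a|=O^*(B^{-1/2})$, the right side is at most $-|a|^2/(4K^2)+O^*(\delta|a|+\delta^2)$. So (\ref{eq:near}) forces $|a|=O^*(\delta)$, and the error term is $O^*(\delta^2/B)$. Lemma~\ref{lem:hinge}(b) now gives (\ref{eq:no}).

\paragraph{The end of the proof}
Multiply the sample by $n$ and translate it into $\{0,\dots,n^2\}$. This changes the maximal log likelihood by the known amount $-n\log n$.

By (\ref{eq:poisson}), (\ref{eq:yes}) and (\ref{eq:no}), there are explicit thresholds with the following property. If the formula is satisfiable, the maximal log likelihood exceeds its threshold by at least $n\delta^2/(4K)$ for some $k$. If not, it falls short by at least this amount for every $k$. Since $n\delta^2/(4K)>2n^{1-5d}$, we can decide satisfiability with $A+1\le n$ calls to an algorithm for the problem of the theorem.

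The real numbers in the construction come from elementary functions, one-dimensional integrals, linear systems of size $O(m)$ and monotone equations. They are needed only to accuracy $n^{-O(1)}$, since errors of that size are absorbed by the margins above. So the instances and thresholds can be computed in time $n^{O(1)}$.

Finally, $\log n$ is of order $m\log m$. Hence $n^{O(1)}=2^{o(\nu)}$ and $(\log n/\log\log n)^2=O(\nu)$. If $c$ is small enough, an algorithm with the stated running time contradicts Assumption~\ref{ass:eth}. \qed

\subsection{Proof of Theorem~\ref{thm:learn}}

\paragraph{The estimator}
Take independent samples $X_1,\dots,X_n$ and $Y_1,\dots,Y_n$ from $f_0$, with $n=\lceil CM\eps^{-2}\log(M/\eps)\rceil$. As in Daskalakis and Kamath (2014) and Suresh et al.\ (2014), candidate components are built from the observations. Let $\mathcal D$ consist of all pairs
\[
 \sigma=|Y_i-Y_{i'}|e^{l/n},\qquad \mu=Y_i+l'\sigma/n,
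\]
where $i\ne i'$ and $l,l'$ are integers of modulus at most $n^2$. Apply Proposition~\ref{prop:dp}(B) to the sample $X$, with $N=n^7$. Call the output $\tilde f$, and let $\hat f$ be its normalization. The number of operations is as claimed.

\paragraph{A good admissible function}
Label each observation by the component that generated it. Call a component \emph{seen} if it generated at least two of the $Y_i$. The total weight $w$ of the unseen components has expectation at most
\[
 \sum_j2\alpha_je^{-n\alpha_j/2}\le2M/n .
\]
So with probability at least $0.98$, we have $w\le200M/n$, and at most $200M$ of the $X_i$ come from unseen components.

Except with probability $O(M/n)\le0.01$, the first two observations $Y,Y'$ of every seen component satisfy $|Y-\mu_j|\le n\sigma_j$ and $\sigma_j/n\le|Y-Y'|\le n\sigma_j$. We work on these events.

Let $f_1$ be the normalized sum of the seen components. By Lemma~\ref{lem:round} with $\delta=1/n$, there is an admissible $f'\ge e^{-5/n}(1-w)f_1$. Every admissible $f$ satisfies $\tau\le f+\tau\le3N^2\tau$. So one observation contributes at most $C\log n$ to $|L(\tilde f)-L(f')|$.

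Let $I$ index the $X_i$ that come from seen components. Then $|I|\ge n/2$. From $L(\tilde f)\ge L(f')-1$ we get
\begin{equation}\label{eq:lr}
 \sum_{i\in I}\log\frac{\tilde f(X_i)+\tau(X_i)}{f_1(X_i)}\ge-CM\log n .
\end{equation}

\paragraph{The end of the proof}
Given the labelled sample $Y$ and the set $I$, the $X_i$ with $i\in I$ are independent with density $f_1$. There are at most $(N^2+1)^M$ admissible functions. By Markov's inequality and a union bound, with probability at least $0.99$ every admissible $f$ satisfies
\[
 \prod_{i\in I}\Bigl\{\frac{f(X_i)+\tau(X_i)}{f_1(X_i)}\Bigr\}^{1/2}
 \le100(N^2+1)^M\Bigl\{\int\sqrt{(f+\tau)f_1}\Bigr\}^{|I|}.
\]
Combining this with (\ref{eq:lr}) and $\int(\tilde f+\tau)\le1+1/N$ gives $d_H(\tilde f+\tau,f_1)^2\le CM(\log n)/n$.

Moreover $d_H(\tilde f,\tilde f+\tau)^2\le1/N$ and $d_H(f_1,f_0)^2\le2w$. Normalization at most doubles the Hellinger distance to a probability density. Hence $d_H(\hat f,f_0)^2\le CM(\log n)/n$ with probability at least $9/10$. This is at most $\eps^2$ if the constant in the definition of $n$ is large enough. \qed

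\section{Conclusion}\label{sec:concl}

For univariate normal mixtures and samples of polynomial spread, the two questions of the introduction have the following answers.
\begin{itemize}
\item The constrained or ratio-penalized log likelihood can be maximized globally to within $1/n$ in time $\exp\{O(\log^3n)\}$, however many components there are.
\item Under the exponential time hypothesis, polynomial time is impossible. For the constraint $b_n=\exp(-n^d)$ with $d\le1/7$, even an error of $n^{1-5d}$ requires time $\exp\{c(\log n/\log\log n)^2\}$.
\end{itemize}
Thus the nearly degenerate components allowed by a vanishing ratio bound, although harmless for consistency, are enough to rule out a polynomial time algorithm.

The algorithm settles a question of complexity and is not meant for practical use. Three questions remain open. The correct power of $\log n$ in the exponent lies between $2$ and $3$, and we have not determined it. The proof of Theorem~\ref{thm:hard} needs $b_n\to0$, so it does not cover a fixed ratio bound. Finally, the hard samples contain ties and are not drawn from the model. They do not exclude a polynomial running time in the setting of Theorem~\ref{thm:learn}.

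\section*{References}
\begingroup\small
\setlength{\parindent}{-1.5em}\setlength{\leftskip}{1.5em}\setlength{\parskip}{2pt}

\hspace*{-1.5em}Aaronson, S., R. Impagliazzo and D. Moshkovitz (2014): AM with multiple Merlins, \emph{IEEE Conference on Computational Complexity}.

Am\'endola, C., M. Drton and B. Sturmfels (2016): Maximum likelihood estimates for Gaussian mixtures are transcendental, \emph{Mathematical Aspects of Computer and Information Sciences}.

Arora, S. (1998): Polynomial time approximation schemes for Euclidean traveling salesman and other geometric problems, \emph{J. ACM}, 45.

Bellman, R. (1973): A note on cluster analysis and dynamic programming, \emph{Math. Biosci.}, 18.

Bhaskara, A., A. T. Suresh and M. Zadimoghaddam (2015): Sparse solutions to nonnegative linear systems and applications, \emph{AISTATS}.

Chen, J. (2017): Consistency of the MLE under mixture models, \emph{Statist. Sci.}, 32.

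Ciuperca, G., A. Ridolfi and J. Idier (2003): Penalized maximum likelihood estimator for normal mixtures, \emph{Scand. J. Statist.}, 30.

Compton, S. and J. Li (2026): Density estimation for Hellinger via minimum-distance estimators: mixtures of Gaussians, log-concave, and more, arXiv:2606.11469.

Daskalakis, C. and G. Kamath (2014): Faster and sample near-optimal algorithms for proper learning mixtures of Gaussians, \emph{COLT}.

Day, N. E. (1969): Estimating the components of a mixture of normal distributions, \emph{Biometrika}, 56.

Genovese, C. R. and L. Wasserman (2000): Rates of convergence for the Gaussian mixture sieve, \emph{Ann. Statist.}, 28.

Ghosal, S. and A. W. van der Vaart (2001): Entropies and rates of convergence for maximum likelihood and Bayes estimation for mixtures of normal densities, \emph{Ann. Statist.}, 29.

Goldreich, O., R. Rubinfeld and M. Sudan (2000): Learning polynomials with queries: the highly noisy case, \emph{SIAM J. Discrete Math.}, 13.

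Greengard, L. and V. Rokhlin (1987): A fast algorithm for particle simulations, \emph{J. Comput. Phys.}, 73.

Hardt, M. and E. Price (2015): Tight bounds for learning a mixture of two Gaussians, \emph{STOC}.

Hathaway, R. J. (1985): A constrained formulation of maximum-likelihood estimation for normal mixture distributions, \emph{Ann. Statist.}, 13.

Hathaway, R. J. (1986): A constrained EM algorithm for univariate normal mixtures, \emph{J. Statist. Comput. Simul.}, 23.

Hennig, C. (2004): Breakdown points for maximum likelihood estimators of location-scale mixtures, \emph{Ann. Statist.}, 32.

Impagliazzo, R. and R. Paturi (2001): On the complexity of $k$-SAT, \emph{J. Comput. System Sci.}, 62.

Jin, C., Y. Zhang, S. Balakrishnan, M. J. Wainwright and M. I. Jordan (2016): Local maxima in the likelihood of Gaussian mixture models: structural results and algorithmic consequences, \emph{NIPS}.

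Kalai, A. T., A. Moitra and G. Valiant (2010): Efficiently learning mixtures of two Gaussians, \emph{STOC}.

Karlin, S. (1968): \emph{Total Positivity}, Stanford University Press.

Li, J. and L. Schmidt (2017): Robust and proper learning for mixtures of Gaussians via systems of polynomial inequalities, \emph{COLT}.

Lindsay, B. G. (1983): The geometry of mixture likelihoods: a general theory, \emph{Ann. Statist.}, 11.

Mahajan, M., P. Nimbhorkar and K. Varadarajan (2012): The planar $k$-means problem is NP-hard, \emph{Theoret. Comput. Sci.}, 442.

Marx, D. and M. Pilipczuk (2015): Optimal parameterized algorithms for planar facility location problems using Voronoi diagrams, \emph{ESA}.

Suresh, A. T., A. Orlitsky, J. Acharya and A. Jafarpour (2014): Near-optimal-sample estimators for spherical Gaussian mixtures, \emph{NIPS}.

Szeg\H{o}, G. (1975): \emph{Orthogonal Polynomials}, 4th ed., American Mathematical Society.

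Tanaka, K. (2007): Strong consistency of the maximum likelihood estimator for finite mixtures of location-scale distributions when penalty is imposed on the ratios of the scale parameters, arXiv:0710.2183.

Tanaka, K. and A. Takemura (2006): Strong consistency of the maximum likelihood estimator for finite mixtures of location-scale distributions when the scale parameters are exponentially small, \emph{Bernoulli}, 12.

Tosh, C. and S. Dasgupta (2018): Maximum likelihood estimation for mixtures of spherical Gaussians is NP-hard, \emph{J. Mach. Learn. Res.}, 18.

Zhang, H. (2026): Minimax Wasserstein rates for Gaussian mixtures with component-specific covariances, arXiv:2612.49006.

\endgroup
\end{document}
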